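\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{question}[equation]{Question}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\cl}{\overline}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\on}[1]{\operatorname{#1}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}

\title[Stable rationality and motivic classes]{Stable rationality and the motivic class of a semisimple group}
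\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a split semisimple group $G$ over $\Z$ such that, over every field, the classifying stack $BG$ is stably rational and $\set{BG}\neq\set{G}^{-1}$ in the Grothendieck ring of stacks. In fact $\set{BG}$ is not a rational function of the class of the affine line. Scavia found tori with the first two properties over fields of characteristic zero having a biquadratic extension, and left open the case of algebraically closed fields.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a field, and let $K_0(\on{Stacks}_F)$ be the Grothendieck ring of stacks of Ekedahl \cite{Ek1}. Every algebraic stack $X$ of finite type over $F$ with affine stabilizers has a class $\set{X}$ in this ring. Classes are additive along stratifications and multiplicative on products, and a vector bundle of rank $m$ over $X$ has class $\LL^m\set{X}$, where $\LL:=\set{\A^1}$. By \cite[Theorem 1.2]{Ek1}, one obtains $K_0(\on{Stacks}_F)$ from the Grothendieck ring of varieties by inverting $\LL$ and all the $\LL^i-1$.

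For a connected linear algebraic group $G$, the \emph{expected class formula} is the equality
\begin{equation}\label{exp}
\set{BG}=\set{G}^{-1}.
\end{equation}
It holds for special groups. Under mild assumptions on $F$, it also holds for $\PGL_2$ and $\PGL_3$ \cite{Ber}, for special orthogonal groups \cite{DY,TV}, and for $\on{G}_2$, $\on{Spin}_7$ and $\on{Spin}_8$ \cite{PT}. In all these cases $BG$ is \emph{stably rational}: the field $F(V)^G$ is stably rational over $F$ for a generically free representation $V$. On the other hand, the finite groups over $\CC$ for which Ekedahl \cite{Ek2} and Scavia \cite{Sc2} disproved the analogous formula $\set{BG}=1$ are counterexamples to Noether's problem. One is led to ask the following.

\begin{question}[{cf. \cite[Question 1.4]{Sc1}, \cite[\S 1]{TV}}]\label{q}
Let $G$ be a connected linear algebraic group over $F$ such that $BG$ is stably rational. Does \eqref{exp} hold?
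\end{question}

Scavia \cite[Theorem 1.5]{Sc1} showed that the answer is negative if $F$ has characteristic zero and has a biquadratic extension. His group is a non-split torus, and the failure of \eqref{exp} is detected by the action of the Galois group of $F$. It disappears over a finite extension, and the case of algebraically closed fields is left open in \cite{Sc1}.

Our main result answers Question \ref{q} over all fields at once.

\begin{thm}\label{main}
Let $N:=35^8$, and let
\[G:=(\SL_N)^{35}\rtimes(\PGL_{35})^{44}\]
be the split semisimple group over $\Z$ defined in Section \ref{secproof}. Over every field $F$:
\begin{enumerate}[label=(\alph*)]
\item $BG$ is stably rational;
\item $\set{BG}\neq\set{G}^{-1}$ in $K_0(\on{Stacks}_F)$;
\item there is no relation $f(\LL)\set{BG}=g(\LL)$ with $f,g\in\Z[x]$ and $f\neq0$.
\end{enumerate}
\end{thm}

The proof has two parts. In one of them we show that \eqref{exp} fails for a central extension $\Gamma$ of $(\PGL_{35})^{44}$ by a split torus. As in \cite{Ek2}, the obstruction comes from torsion in cohomology. Here it appears in the sixth coefficient of a virtual Poincar\'e series with $\F_p$-coefficients, for $p=5$ or $7$. We make no claim about the stable rationality of $B\Gamma$.

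The other part is a general construction that carries the failure of \eqref{exp} from one stable birational type to another. Let
\begin{equation}\label{central}
1\to\Gm^r\to\Gamma\to\cl\Gamma\to1
\end{equation}
be a central extension of split reductive groups. Let $V_1,\dots,V_r$ be representations of $\Gamma$ of the same dimension $n\geq1$, such that $\Gm^r$ acts on $V_j$ through its $j$-th coordinate. If $n$ divides $N$, then $\cl\Gamma$ acts on $\SL(V_j^{\oplus N/n})$ by conjugation, and we set
\[G_N:=\Big(\prod_{j=1}^r\SL(V_j^{\oplus N/n})\Big)\rtimes\cl\Gamma.\]

\begin{thm}\label{transfer}
Let $F$ be any field, and let $N$ be a positive multiple of $n$.
\begin{enumerate}[label=(\alph*)]
\item $BG_N$ is stably birational to $B\cl\Gamma$.
\item Assume that $N\geq3$ and that $\cl\Gamma$ embeds in a product of groups $\GL_m$ with $m<N-1$. Then
\[\set{BG_N}\set{G_N}-\set{B\Gamma}\set{\Gamma}=(\LL^{N-1}-1)\,y/h,\]
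where $y$ is an integral combination of classes of varieties, and $h$ is a product of factors $\LL$ and $\LL^i-1$ with $i$ not divisible by $N-1$.
\end{enumerate}
\end{thm}

Informally, $G_N$ has the Noether problem of $\cl\Gamma$, but it has the normalized motivic class of $\Gamma$ when $\LL$ is a primitive $(N-1)$-th root of unity.

We have not tried to make $G$ small. We also do not decide the converse of Question \ref{q}, namely whether \eqref{exp} forces $BG$ to be stably rational when $F$ is algebraically closed.

Section \ref{secprelim} collects some known facts. Theorem \ref{transfer} is proved in Section \ref{sectransfer}. In Section \ref{seceuler} we introduce the Euler characteristic that we use, and in Sections \ref{secgamma} and \ref{secclass} we define $\Gamma$ and show that it violates \eqref{exp}. Theorem \ref{main} is deduced in Section \ref{secproof}.

\section{Preliminaries}\label{secprelim}

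All stacks are of finite type over $F$, with affine stabilizers. We write
\[g_m:=\set{\GL_m}=\LL^{m(m-1)/2}\prod_{i=1}^m(\LL^i-1).\]
If $\Delta$ is a product of general linear groups, a $\Delta$-torsor over a stack $X$ has class $\set{\Delta}\set{X}$; see \cite[\S 1]{Ek1}. In particular, if $G$ is a closed subgroup of $\Delta$ and $X$ is a $G$-variety, then
\begin{equation}\label{quot}
\set{[X/G]}=\set{(X\times\Delta)/G}/\set{\Delta}.
\end{equation}
The numerator is the class of an algebraic space, hence a sum of classes of varieties.

For a stack $\mc S$, the same relations define a ring $K_0(\on{Stacks}_{\mc S})$ of stacks over $\mc S$, with multiplication given by the fiber product. It is a $K_0(\on{Stacks}_F)$-algebra, and the forgetful map to $K_0(\on{Stacks}_F)$ is linear.

\begin{lemma}\label{BE}
Let $\mc E$ be a vector bundle of rank $m$ on an $\mc S$-stack $X$, and let $B\mc E\to X$ be the classifying stack of its additive group. Then $\set{B\mc E}=\LL^{-m}\set{X}$ in $K_0(\on{Stacks}_{\mc S})$.
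\end{lemma}

\begin{proof}
The section $X\to B\mc E$ is a torsor under the pullback $\mc E_0$ of $\mc E$. It is therefore the fiber over $1$ in an extension $0\to\mc E_0\to\mc E_1\to\mc O\to0$ of vector bundles on $B\mc E$. Since $\mc E_1\setminus\mc E_0\cong X\times\Gm$, we get $(\LL^{m+1}-\LL^m)\set{B\mc E}=(\LL-1)\set{X}$.
\end{proof}

The next result is due to Bessenrodt and Le Bruyn for $d=5,7$. The passage to coprime products is due to Katsylo, Schofield and Saltman; see the survey \cite{CTS}. It is often stated over $\CC$, so we explain why the field plays no role.

\begin{prop}\label{pgl}
For $d\in\set{5,7,35}$, the stack $B\PGL_d$ is stably rational over every field $F$.
\end{prop}

\begin{proof}
Let $d=5$ or $7$, let $U=\Z^d$ be the permutation lattice of the symmetric group $\mathfrak S_d$, and let $M\subset U$ be the root lattice. By the theorem of Procesi and Formanek, valid over any field, the field of $\PGL_d$-invariants of pairs of matrices is $F(U\oplus U\oplus M^{\otimes2})^{\mathfrak S_d}$; see \cite{LL} or \cite[Chapter 9]{Lo}. By \cite{BLB} (see also \cite{Ben}), the $\mathfrak S_d$-lattices $M^{\otimes2}$ and $M^\vee$ have the same flasque class. Faithful lattices with the same flasque class have stably isomorphic invariant fields over any $F$ \cite[Chapter 9]{Lo}. Finally, $F(M^\vee)$ is the function field of the torus $x_1\cdots x_d=1$, and its invariant field is freely generated by the first $d-1$ elementary symmetric functions.

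Now let $V$ be a generically free representation of $\PGL_{35}$, and let $K:=F(V)^{\PGL_{35}}$. The generic algebra over $K$ decomposes as $A=A'\otimes A''$, with factors of degrees $5$ and $7$. Hence
\[F(V)^{\PGL_5\times\PGL_7}\cong K(\GL_1(A)/J),\qquad J:=(\GL_1(A')\times\GL_1(A''))/\Gm,\]
where $\Gm$ is embedded by $z\mapsto(z,z^{-1})$. The character $\on{Nrd}(a')^3\on{Nrd}(a'')^2$ is a retraction onto this $\Gm$, so its kernel is isomorphic to $J$. Thus $J$ has two generically free representations, $A$ and $A'\oplus A''$, with rational quotients $\GL_1(A)/J$ and $\Gm$. By the no-name lemma, $K(\GL_1(A)/J)$ is stably rational over $K$. By the first paragraph it is stably rational over $F$, and hence so is $K$.
\end{proof}

\section{The classes of $G_N$ and $BG_N$}\label{sectransfer}

In this section we prove Theorem \ref{transfer}. Let $\mc S:=B\cl\Gamma$. For the moment fix $j$, and let $\Gamma_j$ be the pushout of \eqref{central} along the $j$-th coordinate. Then $B\Gamma_j\to\mc S$ is a $\Gm$-gerbe. A \emph{twisted bundle} on an $\mc S$-stack $Y$ is a vector bundle of weight $1$ on $Y\times_{\mc S}B\Gamma_j$. Bundles of weight $0$ descend to $Y$. The representation $V_j$ gives a twisted bundle $\mc V$ of rank $n$ on $\mc S$.

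Let $\mc B_m\to\mc S$ be the stack of twisted bundles of rank $m$. We have
\begin{equation}\label{B1BN}
\mc B_0=\mc S,\qquad \mc B_1\cong B\Gamma_j,\qquad \mc B_N\cong B(\GL(V_j^{\oplus N/n})\rtimes\cl\Gamma).
\end{equation}
Indeed, a twisted line bundle is the same as a trivialization of the gerbe, and $\mc B_N\to\mc S$ is a gerbe with the section $\mc V^{\oplus N/n}$. In $K_0(\on{Stacks}_{\mc S})$, put
\[b_m:=\set{\mc B_m},\qquad a_i:=\set{[\on{Gr}(i,V_j)/\cl\Gamma]}.\]
As in \cite{TV,PT}, we obtain relations by stratifying a vector bundle.

\begin{lemma}\label{recursion}
For $m\geq1$ we have
\[(\LL^{mn}-1)\,b_m=\sum_{i=1}^{\min(m,n)}\LL^{-i(m-i)}a_i\,b_{m-i}.\]
\end{lemma}

\begin{proof}
Let $\mc E$ be the universal twisted bundle on $\mc B_m$. Then $\mc Hom(\mc E,\mc V)$ is a vector bundle of rank $mn$ on $\mc B_m$. Stratify it by the rank $i$ of the homomorphism. The $i$-th stratum classifies a subbundle $\mc U\subset\mc V$ of rank $i$, a twisted bundle $\mc E'$ of rank $m-i$, and an extension $0\to\mc E'\to\mc E\to\mc U\to0$. So it is the classifying stack of the vector bundle $\mc Hom(\mc U,\mc E')$ over $[\on{Gr}(i,V_j)/\cl\Gamma]\times_{\mc S}\mc B_{m-i}$. By Lemma \ref{BE}, its class is $\LL^{-i(m-i)}a_ib_{m-i}$. For $i=0$ this is $b_m$.
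\end{proof}

\begin{lemma}\label{coprime}
Let $\ell:=N-1\geq1$. Then $g_\ell b_\ell=g_1b_1$ and $a_1b_\ell=\set{\PP^{n-1}}b_\ell$.
\end{lemma}

\begin{proof}
Suppose that $Y$ carries a twisted line bundle. Tensoring with its inverse identifies twisted bundles on $Y$ with ordinary ones. Hence $Y\times_{\mc S}\mc B_m\cong Y\times B\GL_m$, and the pullback of $[\on{Gr}(1,V_j)/\cl\Gamma]$ to $Y$ is a projectivized vector bundle. This gives
\[b_m\set{Y}=g_m^{-1}\set{Y},\qquad a_1\set{Y}=\set{\PP^{n-1}}\set{Y}.\]
We may take $Y=\mc B_1$. We may also take $Y=\mc B_\ell$, since $\det(\mc V)^{\otimes N/n}\otimes\det(\mc E)^{-1}$ has weight $N-\ell=1$. The second identity follows, and so does $g_\ell^{-1}b_1=b_\ell b_1=g_1^{-1}b_\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
(a) Let $V_0$ be a generically free representation of $\cl\Gamma$. Let $G_N$ act on
\[V_0\oplus\bigoplus_{j=1}^r\on{End}(V_j^{\oplus N/n}),\]
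where on the $j$-th endomorphism algebra the $j$-th special linear group acts by left multiplication and $\cl\Gamma$ acts by conjugation. On the open set where the $r$ endomorphisms are invertible, the projection to $V_0$ and the determinants define an $(\SL_N)^r$-torsor over $V_0\times\Gm^r$. The group $\cl\Gamma$ acts trivially on the factor $\Gm^r$. Thus the representation is generically free, and its invariant field is purely transcendental over $F(V_0)^{\cl\Gamma}$.

(b) Let $\ell:=N-1\geq2$, and let $O$ be the ring obtained from $\Z[\LL]$ by inverting $\LL$ and the $\LL^i-1$ with $\ell\nmid i$. Let $\mc A\subset K_0(\on{Stacks}_{\mc S})$ be the $O$-span of the classes $\set{[X/\cl\Gamma]}$, where $X$ is a $\cl\Gamma$-variety. It is a subring and contains the $a_i$.

Since $\gcd(\ell,n)=1$, the element $\LL^{mn}-1$ is a unit of $O$ for $0<m<\ell$ and for $m=N$. By Lemma \ref{recursion} and induction, $b_m\in\mc A$ for $m<\ell$. Now take $m=N$ in that lemma and multiply by $g_N=\LL^\ell(\LL^N-1)g_\ell$, which is divisible by $\LL^\ell-1$. The terms with $i\geq2$ land in $(\LL^\ell-1)\mc A$. The term with $i=1$ is computed by Lemma \ref{coprime}, and we find
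\[g_Nb_N\in\frac{(\LL^N-1)(\LL^n-1)}{(\LL-1)(\LL^{Nn}-1)}\,g_1b_1+(\LL^\ell-1)\mc A.\]
The fraction lies in $1+(\LL^\ell-1)O$, because $\LL^N\equiv\LL$ modulo $\LL^\ell-1$. Therefore
\[g_Nb_N\in g_1b_1+(\LL^\ell-1)\mc A.\]

Multiply these relations for $j=1,\dots,r$ and forget the map to $\mc S$. By \eqref{B1BN}, the fiber product of the $r$ stacks $\mc B_1$ is $B\Gamma$. The fiber product of the $r$ stacks $\mc B_N$ is $BG'$, where $G':=\prod_j\GL(V_j^{\oplus N/n})\rtimes\cl\Gamma$. By \eqref{quot} and the assumption on $\cl\Gamma$, the image of $\mc A$ lies in the $O$-span of the classes of varieties. So $g_N^r\set{BG'}-g_1^r\set{B\Gamma}$ has the form $(\LL^\ell-1)y/h$ of the statement.

Finally, $BG_N\to BG'$ and $\Gamma\to\cl\Gamma$ are $\Gm^r$-torsors, and $\set{\SL_N}=g_N/g_1$. Hence
\[\set{BG_N}\set{G_N}-\set{B\Gamma}\set{\Gamma}=\set{\cl\Gamma}\big(g_N^r\set{BG'}-g_1^r\set{B\Gamma}\big).\qedhere\]
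\end{proof}

\section{An Euler characteristic with finite coefficients}\label{seceuler}

Let $k$ be an algebraically closed field, and let $p\neq\on{char}k$ be a prime. We fix a compatible system of $p$-power roots of unity. We write $H^*$ for \'etale cohomology with coefficients in $\F_p$, and $\beta$ for the Bockstein homomorphism.

We use the weight complexes of Gillet and Soul\'e \cite{GS}, in the form given by Bondarko, who applied them to Ekedahl's invariants in \cite{Bo3}. Let $\on{DM}$ be Voevodsky's category of geometric motives over $k$, with the exponential characteristic inverted. The functor $H^*$ extends to $\on{DM}$. We need three results, all valid in every characteristic.

\begin{enumerate}[label=(\roman*)]
\item (\cite{Vo,De,Ke}.) A closed immersion $Z\subset X$ of smooth varieties, of codimension $c$, has a Gysin triangle $M(X\setminus Z)\to M(X)\to M(Z)(c)[2c]$, compatible with transversal base change. Every variety has an effective motive with compact support $M^c(X)$. These motives satisfy localization and the K\"unneth formula, and $M^c(X)=M(X)^\vee(m)[2m]$ for $X$ smooth of dimension $m$.

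\item (\cite{Bo1,Bo2}.) There is an exact functor $M\mapsto M^\bullet$ from $\on{DM}$ to the bounded homotopy category of Chow motives. It is the identity on Chow motives, preserves effectivity, commutes with the twist $(1)[2]$, and induces an isomorphism of Grothendieck groups. There is a weight spectral sequence $H^b(M^j)\Rightarrow H^{b-j}(M)$, functorial from the second page on.

\item (Gabber; see \cite[Theorem 2.1]{IT}.) For every smooth irreducible variety $X$ there is a dominant, generically finite morphism $Y\to X$ of degree prime to $p$, where $Y$ is the complement of a strict normal crossings divisor in a smooth irreducible projective variety.
\end{enumerate}

Let $E_j^b(M)$ be the homology of the complex $H^b(M^\bullet)$ at $H^b(M^j)$. These groups form the second page of the spectral sequence, and the differential $d_i$ goes from position $(j,b)$ to position $(j-i,b-i+1)$. We index the weight filtration so that $W_bH^m/W_{b-1}H^m$ is a subquotient of $E^b_{b-m}$. For smooth $X$ we write $E^b_j(X):=E_j^b(M(X))$. The Gysin triangle gives exact sequences
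\begin{equation}\label{gysin}
E_j^{b-2c}(Z)\to E_j^b(X)\to E_j^b(X\setminus Z)\xrightarrow{\partial}E_{j-1}^{b-2c}(Z).
\end{equation}
The motive of a split torus is a sum of motives $\Z(i)[i]$. Hence $H^i(\Gm^j)$ is pure of weight $2i$, and
\begin{equation}\label{torus}
E_j^{2j}(\Gm^j)=H^j(\Gm^j),\qquad E_j^{2j+1}(\Gm^j)=0.
\end{equation}

\begin{lemma}\label{basic}
Let $X$ be a smooth irreducible variety.
\begin{enumerate}[label=(\alph*)]
\item $E_j^b(X)=0$ unless $0\leq2j\leq b$. In particular, the weights of $H^m(X)$ lie between $m$ and $2m$.
\item Removing a closed subset of codimension at least $c$ does not change $E_j^b(X)$ for $b<2c$.
\item Let $Y$ be smooth and irreducible, and let $Y\to X$ be dominant and generically finite of degree prime to $p$. If $b\leq2j+1$, then $E_j^b(X)\to E_j^b(Y)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
A closed subset can be removed one smooth stratum at a time. Moreover, pullback along a finite flat morphism of degree prime to $p$ is injective on $E_j^b$, because the transpose of its graph gives a transfer.

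We prove (a) by induction on $\dim X$. If $j<0$ or $b<2j$, the outer terms of \eqref{gysin} vanish, so $E_j^b$ is unchanged by passing to dense open subsets. By (iii) and the transfer, $E_j^b(X)$ then embeds in the corresponding group of a smooth projective variety, which is zero. Part (b) follows from (a) and \eqref{gysin}. If $b\leq2j+1$, the first term of \eqref{gysin} vanishes by (a), so restriction to dense open subsets is injective. Together with the transfer, this gives (c).
\end{proof}

Let $G$ be a linear algebraic group over $k$. Following Totaro \cite{To}, choose a representation $V$ and an open subset $U\subset V$, with complement of large codimension $c$, such that $U\to U/G$ is a $G$-torsor over a smooth variety. By homotopy invariance and Lemma \ref{basic}, in any fixed range of degrees the spectral sequence of $U/G$ is independent of these choices once $c$ is large. This defines $E_j^b(BG)$ and the weight filtration on $H^*(BG)$.

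A $G$-torsor $P$ over a smooth variety $Y$ gives morphisms $Y\leftarrow(P\times U)/G\to U/G$. Through them we obtain a filtered homomorphism $H^*(BG)\to H^*(Y)$ and homomorphisms $E_j^b(BG)\to E_j^b(Y)$, all denoted by $x\mapsto x(P)$. Conversely, any rule $P\mapsto x(P)\in E_j^b(Y)$ that commutes with pullback comes from an element of $E_j^b(BG)$, namely its value on $U\to U/G$.

A class in $H^{2i}(BG)$ which is a polynomial in Chern classes of representations is pulled back from a product of Grassmannians. Such a class lies in $W_{2i}$ and is killed by $\beta$.

\begin{prop}\label{mu}
There is a ring homomorphism $\mu\colon K_0(\on{Stacks}_k)\to\Q(t)$ with $\mu(\LL)=t^2$, such that $\mu\set{X}$ is a polynomial of degree at most $2\dim X$ for every variety $X$. For every linear algebraic group $G$, we have in $\Q((t^{-1}))$
\[\mu\set{BG}=t^{-2\dim G}\sum_{b\geq0}\chi_b(G)\,t^{-b},\qquad\chi_b(G):=\sum_j(-1)^j\dim E_j^b(BG).\]
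\end{prop}

\begin{proof}
By (ii), the Poincar\'e polynomial of Chow motives extends to a ring homomorphism $K_0(\on{DM})\to\Z[t^{\pm1}]$, given by $M\mapsto\sum(-1)^j\dim E_j^b(M)\,t^b$. By Poincar\'e duality, dualizing $M$ replaces $t$ by $t^{-1}$. Let $\mu\set{X}$ be the image of $M^c(X)$. It is a polynomial because $M^c(X)$ is effective. For $X$ smooth of dimension $m$ we get
\begin{equation}\label{dual}
\mu\set{X}=t^{2m}\sum_{j,b}(-1)^j\dim E_j^b(X)\,t^{-b}.
\end{equation}
The degree bound follows by stratification. Since $\mu(\LL)=t^2$, the homomorphism extends to $K_0(\on{Stacks}_k)$.

With $U\subset V$ as above, $\LL^{\dim V}\set{BG}=\set{U/G}+\set{[(V\setminus U)/G]}$. By \eqref{quot}, the image of the last term has degree at most $2(\dim V-c-\dim G)$. Apply \eqref{dual} to $U/G$ and let $c$ tend to infinity.
\end{proof}

The next lemma controls the extreme terms of the spectral sequence. Its proof adapts the residue method used for unramified cohomology by Bogomolov \cite{Bog}, Peyre \cite{Pe}, and Kahn and Nguyen \cite{KN}.

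\begin{lemma}\label{detect}
Let $\Pi$ be a finite $p$-group, let $b\in\set{2j,2j+1}$, and let $x\in E_j^b(B\Pi)$. If $x(P)=0$ for every $\Pi$-torsor $P$ over $\Gm^j$, then $x=0$.
\end{lemma}

\begin{proof}
We use induction on $j$, for all $\Pi$ at once. The case $j=b=0$ is clear. By Lemma \ref{basic}(a), we have $E_0^1(B\Pi)=W_1H^1(B\Pi)\subset\on{Hom}(\Pi,\F_p)$. A non-zero character remains non-zero on some torsor induced from a Kummer cover of $\Gm$, whereas $W_1H^1(\Gm)=0$. Thus $E_0^1(B\Pi)=0$.

Let $j\geq1$ and $m:=|\Pi|$. Let $g\in\Pi$, with centralizer $C(g)$, and let $P'$ be a $C(g)$-torsor over a smooth variety $Y'$. Take the product of $P'$ with the Kummer cover of $\Gm$ of degree $m$, and push it out along
\[C(g)\times\Z/m\to\Pi,\qquad(h,a)\mapsto hg^a.\]
We obtain a $\Pi$-torsor $P'_g$ over $Y'\times\Gm$. The residue of $x(P'_g)$ along $Y'\times\set{0}$ commutes with pullback in $Y'$, so it defines an element $x_g\in E_{j-1}^{b-2}(BC(g))$. This element vanishes on all torsors over $\Gm^{j-1}$, and so $x_g=0$ by induction.

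Now let $P$ be a $\Pi$-torsor over a smooth irreducible variety $Y$. We must show that $x(P)=0$. By (iii) and Lemma \ref{basic}(c), we may assume that $Y$ is the complement of a strict normal crossings divisor in a smooth projective variety $\cl Y$. Let $D$ be a component of this divisor, with function field $\kappa$ and local equation $\pi$.

Since $\kappa/k$ is separably generated, the henselization of $\mc O_{\cl Y,D}$ is isomorphic to that of $\kappa[\pi]_{(\pi)}$. Let $K^h$ be its fraction field. The maximal pro-$p$ Galois group of $K^h$ is the product of that of $\kappa$ with a copy of $\Z_p$, which acts on the $p$-power roots of $\pi$. Hence $P$ and $P'_g$ become isomorphic over $K^h$, for some $g\in\Pi$ and some $C(g)$-torsor $P'$ over a dense open subset $D'\subset D$. After shrinking $D'$, this isomorphism is defined on the complement of $D'$ in a common \'etale neighborhood of $D'\subset\cl Y$ and $D'\times\set{0}\subset D'\times\A^1$. Residues commute with \'etale pullback, so the residue of $x(P)$ along $D'$ is $x_g(P')=0$.

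We now put the boundary components back one at a time. At each step, the obstruction in \eqref{gysin} to extending the class lies in $E_{j-1}^{b-2}$ of an open subset of a component. We have just seen that it vanishes generically, so it vanishes by Lemma \ref{basic}(c). Thus $x(P)$ comes from $E_j^b(\cl Y)$, which is zero because $j\geq1$.
\end{proof}

\section{The group $\Gamma$}\label{secgamma}

Let $\Lambda$ be the lattice of rank $9$ with basis $e,x_1,\dots,x_4,y_1,\dots,y_4$, and let $\epsilon,\xi_i,\eta_i$ be the corresponding coordinates. Let $S\subset\Lambda$ consist of the following $44$ vectors:
\[
\begin{array}{llr}
e,\quad x_i,\quad y_i&&(9),\\
e+x_i,\quad e+y_i&&(8),\\
e+x_i+x_j,\quad y_i-y_j&\text{for }i<j&(12),\\
e+x_i+y_j&\text{for }i\neq j&(12),\\
e+x_1+x_j+y_1-y_j&\text{for }j=2,3,4&(3).
\end{array}
\]
A \emph{relation} is an element of the kernel of $\Z^S\to\Lambda$. Each of the $35$ vectors $s$ below the first row can be written as $s'\pm s''$, with $s'$ and $s''$ in earlier rows. We fix one such expression for each $s$. The resulting relations form a basis of the lattice of all relations.

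Let $d\in\set{5,7,35}$. Let $T$ be the split torus with character lattice $\Lambda$, embedded in the center $\Gm^S$ of $(\GL_d)^S$ by the characters $s\in S$. We define split reductive groups over $\Z$ by
\[\Gamma:=(\GL_d)^S/T,\qquad\cl\Gamma:=(\PGL_d)^S,\qquad Z:=\Gm^S/T.\]
Groups of this shape, and their torsors, are studied in \cite{CR}. The characters of $Z$ are the relations, so our basis identifies $Z$ with $\Gm^r$, where $r=35$. We thus have an extension \eqref{central}.

Let $L_s$ be the standard representation of the $s$-th factor $\GL_d$. To the expression $s=s'+s''$ we attach $L_s\otimes L_{s'}^\vee\otimes L_{s''}^\vee$, and to $s=s'-s''$ we attach $L_s\otimes L_{s'}^\vee\otimes L_{s''}$. This gives representations $V_1,\dots,V_r$ of $\Gamma$ as in the introduction, of dimension $n=d^3$.

\begin{lemma}\label{torsors}
The $\cl\Gamma$-torsor given by Azumaya algebras $(A_s)_{s\in S}$ of degree $d$ on a variety $Y$ lifts to $\Gamma$ if and only if $\sum m_s[A_s]=0$ in $\on{Br}(Y)$ for every relation $(m_s)$. Over a field, the lift is unique up to isomorphism.
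\end{lemma}

\begin{proof}
The obstruction to lifting lies in $H^2(Y,Z)$, and the character $(m_s)$ sends it to $\sum m_s[A_s]$. Over a field $K$, the group $H^1(K,Z)=0$ acts transitively on the isomorphism classes of lifts.
\end{proof}

For the rest of this section and the next, we work over $k$ and assume that $p$ divides $d$. In particular $p\geq5$. Let $\Omega:=\Lambda/p\Lambda$, and let $Q:=\sum_{i=1}^4\xi_i\eta_i$, a quadratic form of rank $8$ on $\Omega$.

\begin{lemma}\label{points}
The quadratic forms on $\Omega$ that vanish on $S$ are exactly the multiples of $Q$. The elements $s^2\in\Sym^2\Omega$, for $s\in S$, are linearly independent, and so are the elements $s^3\in\Sym^3\Omega$.
\end{lemma}

\begin{proof}
Vanishing on the first four rows of the list means that the form is $\sum\lambda_i\xi_i\eta_i$. Vanishing on the last row then means that $\lambda_1=\lambda_j$ for all $j$. So the $44$ squares span a hyperplane in the $45$-dimensional space $\Sym^2\Omega$, and are independent. If $\sum\lambda_ss^3=0$, differentiating along $c\in\Omega^\vee$ gives $\sum3\lambda_sc(s)s^2=0$. Thus $\lambda_sc(s)=0$ for all $c$, and $\lambda_s=0$.
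\end{proof}

Let $\omega\in H^2(B\PGL_d)$ be the $p$-primary part of the class of the extension $1\to\mu_d\to\SL_d\to\PGL_d\to1$. Let $\omega_s\in R:=H^2(B\Gamma)$ be its pullback along the $s$-th projection.

\begin{lemma}\label{cohom}
\begin{enumerate}[label=(\alph*)]
\item The $\omega_s$ form a basis of $R$, and $\Sym^*R$ injects into $H^*(B(\GL_d)^S)$.
\item The kernel $I$ of the map $R\to\Omega$, $\omega_s\mapsto s$, has dimension $35$ and consists of first Chern classes of characters.
\item $H^5(B\Gamma)$ is spanned by the products $a\,\beta a'$ with $a,a'\in R$.
\item For $i=2,3$, there is a polynomial in Chern classes of representations of $\Gamma$ which has the same image as $\omega_s^i$ in $H^{2i}(B(\GL_d)^S)$.
\item $\omega_s\,\beta\omega_s=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a split reductive group, the cohomology of the classifying stack with coefficients in $\Z/p^i$ is naturally isomorphic to that of the classifying space of its complex points \cite{FP}. The group $\pi:=\pi_1(\Gamma(\CC))=\Z^S/d\Lambda^\vee$ is isomorphic to $\Z^{35}\oplus(\Z/d)^9$, and there is a fibration
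\[B\on{SU}(d)^S\to B\Gamma(\CC)\to K(\pi,2).\]
The reduced cohomology of the fiber is concentrated in even degrees $\geq4$. In degrees $\leq2p$, the cohomology ring of the base is generated by $H^2$ and $\beta H^2$. The Serre spectral sequence now gives (c) and $\dim R=44$. The same argument for $\PGL_d$ shows that the kernel of $H^4(B\PGL_d)\to H^4(B\SL_d)$ is spanned by $\omega^2$.

The pullback of $\SL_d\to\PGL_d$ to $\GL_d$ is the cover obtained by extracting a $d$-th root of the determinant. So $\omega$ pulls back to a non-zero multiple of $c_1$ on $B\GL_d$, and (a) follows. For a relation $(m_s)$, the product $\prod\det_s^{m_s}$ is a character of $\Gamma$. This gives (b).

Let $L$ be the standard representation of $\GL_d$, and let $\nu_i$ denote the sum of the $i$-th powers of the Chern roots. The ranks of $L$ and $\bigwedge^2L^\vee$ are divisible by $p$, and $c_1(\bigwedge^2L^\vee)=(1-d)c_1=c_1$. Expanding the power sums, we find in $H^*(B\GL_d)$
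\[\nu_2(L\otimes L^\vee)=-2c_1^2,\qquad\nu_3\big(L\otimes L\otimes{\textstyle\bigwedge^2}L^\vee\big)=6c_1^3.\]
Both representations factor through $\PGL_d$, which proves (d). The class $\nu_2(L\otimes L^\vee)\in H^4(B\PGL_d)$ is non-zero and dies on $B\SL_d$, so it is a non-zero multiple of $\omega^2$. Hence $2\omega\,\beta\omega=\beta(\omega^2)=0$, which proves (e).
\end{proof}

Let $\mc H\subset\SL_p$ be the Heisenberg group of order $p^3$ and exponent $p$, embedded in $\SL_d$ by $g\mapsto g\otimes1$. Its image in $\PGL_d$ is $\F_p^2$, and in suitable coordinates $\omega$ restricts to the product of the two coordinate characters. Thus two classes $u,v\in H^1(Y)$ define an Azumaya algebra $(u,v)$ of degree $d$ on $Y$. The value of $\omega$ on it is $uv$, and its Brauer class is the image of $uv$. From Lemma \ref{torsors} we obtain the following.

\begin{lemma}\label{test}
Let $\theta\colon\Omega\to H^2(Y)$ be a linear map such that, for every $s\in S$, the class $\theta(s)$ is a product of two elements of $H^1(Y)$. Then there is a $\Gamma$-torsor $P$ over $Y$ with $\omega_s(P)=\theta(s)$ for all $s$.\qed
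\end{lemma}

\section{The class of $B\Gamma$}\label{secclass}

Our goal is a lower bound for $\chi_6(\Gamma)$. The first step uses the large rank of $Q$ and the inequality $p\geq5$.

\begin{lemma}\label{top}
The groups $E_3^6(B\Gamma)$, $E_3^7(B\Gamma)$ and $E_4^8(B\Gamma)$ are zero.
\end{lemma}

\begin{proof}
Let $\Pi$ be the image of $\mc H^S$ in $\Gamma$. It is a central extension of $(\F_p^2)^S$ by $Z[p]$. Consider a $\Gamma$-torsor over a field $K\supset k$, with algebras $A_s$. An algebra of degree $p$ becomes cyclic over an extension of degree prime to $p$, and an algebra of degree $d/p$ splits over such an extension. So there is an extension $K'/K$ of degree prime to $p$ over which every $A_s$ has the form $(u_s,v_s)$.

The resulting $(\F_p^2)^S$-torsor lifts to $\Pi$. Indeed, the obstruction dies in $H^2(K',Z)$, and $H^2(K',Z[p])$ injects into this group. By the uniqueness in Lemma \ref{torsors}, our $\Gamma$-torsor is induced from $\Pi$ over $K'$. Applying this to the generic torsor and using Lemma \ref{basic}(c), we see that $E_j^b(B\Gamma)\to E_j^b(B\Pi)$ is injective for $b\leq2j+1$.

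By Lemma \ref{detect} and \eqref{torus}, it follows that $E_3^7(B\Gamma)=0$. Now let $j\in\set{3,4}$ and $x\in E_j^{2j}(B\Gamma)$. It suffices to show that $x(P)=0$ for every $\Gamma$-torsor $P$ over $\Gm^j$ which is induced from $\Pi$.

The Picard group of $\Gm^j$ is trivial. By Lemma \ref{cohom}(b), there is therefore a linear map
\[\theta\colon\Omega\to H^2(\Gm^j)={\textstyle\bigwedge^2}\F_p^j\]
with $\theta(s)=\omega_s(P)$, and each $\theta(s)$ is decomposable. Let $\psi$ be an endomorphism of the torus $\Gm^j$ such that $\psi^*\theta=\theta$. The algebras of $P$ and $\psi^*P$ have the same Brauer classes, so the two torsors are generically isomorphic by Lemma \ref{torsors}. By Lemma \ref{basic}(c) and \eqref{torus},
\[x(P)=x(\psi^*P)=\det(\psi)\,x(P).\]
It remains to find such a $\psi$ with $\det\psi\not\equiv1\pmod p$.

If $j=3$, we take inversion. Suppose that $j=4$. The quadratic form $w\mapsto\theta(w)^2\in\bigwedge^4\F_p^4$ vanishes on $S$ and has rank at most $6$. By Lemma \ref{points} it is zero, so every element of $\theta(\Omega)$ is decomposable. A linear space of decomposable elements of $\bigwedge^2\F_p^4$ is contained either in the exterior square of a hyperplane, or in $u\wedge\F_p^4$ for some $u\neq0$. We change coordinates by an element of $\SL_4(\Z)$, so that the hyperplane is spanned by the first three basis vectors, or $u$ is the first basis vector. In the first case take $\psi=\on{diag}(1,1,1,-1)$. In the second take $\psi=\on{diag}(\frac{p+1}2,2,2,2)$, whose determinant is congruent to $4$.
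\end{proof}

\begin{lemma}\label{h6}
We have $\dim W_6H^6(B\Gamma)\geq\binom{37}{3}+35\cdot44+44=9354$.
\end{lemma}

\begin{proof}
By Lemma \ref{cohom}(a), (b) and (d), the image of $W_6H^6(B\Gamma)$ in $H^6(B(\GL_d)^S)$ contains the subspace
\[\Sym^3I+\sum_sI\,\omega_s^2+\sum_s\F_p\,\omega_s^3\ \subset\ \Sym^3R.\]
Filter $\Sym^3R$ by the powers of the ideal generated by $I$. The graded pieces are $\Sym^iI\otimes\Sym^{3-i}\Omega$, and Lemma \ref{points} shows that the sum is direct.
\end{proof}

To bound weights from below, we evaluate classes on torsors over $\Gm^2\times Y$, with $Y$ smooth. Let $\sigma,\tau\in H^1(\Gm^2)$ be the classes of the coordinates, so that $\sigma^2=\tau^2=\beta\sigma=\beta\tau=0$. Let
\[\rho\colon H^m(\Gm^2\times Y)\to H^{m-2}(Y)\]
be the coefficient of $\sigma\tau$ in the K\"unneth decomposition. It is induced by the summand $M(Y)(2)[2]$ of $M(\Gm^2\times Y)$, and so it lowers weights by $4$. By Lemma \ref{basic}(a),
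\begin{equation}\label{rho}
\rho(W_{m+1}H^m)=0.
\end{equation}
By approximation, we may also take for $Y$ the classifying stack of a finite group.

\begin{lemma}\label{h4}
We have $\dim H^4(B\Gamma)/W_5H^4(B\Gamma)\geq316$.
\end{lemma}

\begin{proof}
Let $q\in\Sym^2R$ lie in $W_5$. We view $q$ as a quadratic form on $R^\vee$, with polar form $B_q$. The space $R^\vee$ has the basis $(\delta_s)$ dual to $(\omega_s)$, and it contains $\Omega^\vee$ as the annihilator of $I$.

Let $s\in S$ and $c\in\Omega^\vee$ satisfy $c(s)=0$. On $\Gm^2\times\PP^1$, set
\[A_s:=\mc End(\mc O(1)\oplus\mc O^{d-1}),\qquad A_{s'}:=(c(s')\sigma,\tau)\quad\text{for }s'\neq s.\]
For every $s'\in S$, including $s$, the Brauer class of $A_{s'}$ is the image of $c(s')\sigma\tau$. By Lemma \ref{torsors}, these algebras come from a $\Gamma$-torsor $P$. The class $\omega_s(P)$ is a generator $z$ of $H^2(\PP^1)$, and $q(P)=B_q(c,\delta_s)\,\sigma\tau z$. By \eqref{rho}, we get $B_q(c,\delta_s)=0$.

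It follows that there are scalars $\lambda_s$ with $B_q(c,\delta_s)=2\lambda_sc(s)$ for all $c\in\Omega^\vee$. Then $\Omega^\vee$ lies in the radical of $q-\sum\lambda_s\omega_s^2$, and so this form belongs to $\Sym^2I$. The image of $\Sym^2R$ in $H^4/W_5$ therefore has dimension at least $\binom{45}2-\binom{36}2-44=316$.
\end{proof}

For the last bound we need a finite group of the kind used by Saltman \cite{Sa} and Bogomolov \cite{Bog}.

\begin{lemma}\label{saltman}
There is a finite $p$-group $\Pi_0$, with classes $u_1,\dots,u_4,v_1,\dots,v_4\in H^1(B\Pi_0)$ and $\gamma\in H^2(B\Pi_0)$, such that $u_iv_j=\delta_{ij}\gamma$ and $\beta\gamma\neq0$.
\end{lemma}

\begin{proof}
Let $u_i,v_i$ be a basis of $M:=H^1(B\F_p^8)$. Let $K\subset\bigwedge^2M$ be the span of the classes $u_iv_j$ for $i\neq j$ and $u_iv_i-u_1v_1$. Let $\Pi_0$ be the central extension of $\F_p^8$ by $K^\vee$ whose transgression is the inclusion $K\subset H^2(B\F_p^8)$, and let $\gamma$ be the image of $u_1v_1$.

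In the Hochschild--Serre spectral sequence, the term in position $(0,2)$ is the sum of $\bigwedge^2K$ and the space of Bocksteins. The differential $d_2$ is injective on the first summand, because the transgression is injective. The second summand transgresses onto $\beta K$. Hence the kernel of $H^3(B\F_p^8)\to H^3(B\Pi_0)$ is $M\cdot K+\beta K$.

Now $H^3(B\F_p^8)=\bigwedge^3M\oplus(M\otimes\beta M)$. The subspace $M\cdot K$ lies in the first summand, and $\beta$ maps $\bigwedge^2M$ injectively to the second. Since $u_1v_1\notin K$, we conclude that $\beta\gamma\neq0$.
\end{proof}

\begin{lemma}\label{h5}
We have $\dim W_6H^5(B\Gamma)\leq315$.
\end{lemma}

\begin{proof}
By Lemma \ref{cohom}(b) and (c), the map $a\otimes a'\mapsto a\,\beta a'$ induces a surjection $R\otimes\Omega\to H^5(B\Gamma)$. Let $\alpha\in R\otimes\Omega$ map into $W_6$, and let $\cl\alpha$ be its image in $\Omega\otimes\Omega$. If $\theta\colon\Omega\to H^2(\Gm^2\times Y)$ is as in Lemma \ref{test}, then by \eqref{rho} the map $w\otimes w'\mapsto\rho(\theta(w)\,\beta\theta(w'))$ kills $\cl\alpha$. We use two choices of $\theta$.

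First let $Y=B(\Z/p)$, let $u$ generate $H^1(Y)$, and let $c,c'\in\Omega^\vee$. For $\theta(w):=u\,(c(w)\sigma+c'(w)\tau)$ we have
\[\rho(\theta(w)\,\beta\theta(w'))=\big(c(w)c'(w')-c'(w)c(w')\big)\,u\,\beta u.\]
Since $u\,\beta u\neq0$, every alternating form kills $\cl\alpha$. Thus $\cl\alpha$ is symmetric, say $\cl\alpha=\sum\lambda_iw_i\otimes w_i$.

Next let $Y=B\Pi_0$, and put
\[u(w):=\sum\xi_i(w)u_i,\qquad v(w):=\sum\eta_i(w)v_i,\qquad\theta(w):=\epsilon(w)\sigma\tau+\sigma v(w)+u(w)\tau.\]
We have $u(w)v(w)=Q(w)\gamma$. If $s\in S$ and $\epsilon(s)=1$, then $\theta(s)=(\sigma+u(s))(\tau+v(s))$, because $Q(s)=0$. For the other $s\in S$ we have $\epsilon(s)=0$, and one of $u(s)$, $v(s)$ is zero. So Lemma \ref{test} applies. From $\theta(w)^2=-2Q(w)\,\sigma\tau\gamma$ we deduce
\[\rho(\theta(w)\,\beta\theta(w))=-Q(w)\,\beta\gamma.\]
Since $\beta\gamma\neq0$, we get $\sum\lambda_iQ(w_i)=0$.

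By Lemma \ref{points}, this means that $\cl\alpha$ is a combination of the tensors $s\otimes s$. So $\alpha$ lies in the span of $I\otimes\Omega$ and the tensors $\omega_s\otimes s$. The latter map to zero by Lemma \ref{cohom}(e). Hence $\dim W_6H^5(B\Gamma)\leq\dim(I\otimes\Omega)=35\cdot9=315$.
\end{proof}

\begin{prop}\label{gamma}
We have $\mu(\set{B\Gamma}\set{\Gamma})\neq1$.
\end{prop}

\begin{proof}
Write $E_j^b:=E_j^b(B\Gamma)$. By Lemmas \ref{basic}(a) and \ref{top},
\[\chi_6(\Gamma)=\dim E_0^6-\dim E_1^6+\dim E_2^6.\]
The group $E_0^6$ surjects onto $W_6H^6$, so it has dimension at least $9354$ by Lemma \ref{h6}. Since $E_3^7=E_4^8=0$, we have $H^4=W_6H^4$, so $\dim E_2^6\geq316$ by Lemma \ref{h4}.

From the second page on, no differential leaves position $(1,6)$. Those arriving there start from subquotients of $E_3^7$, of $E_4^8$, and of groups which vanish by Lemma \ref{basic}(a). Hence $E_1^6=W_6H^5/W_5H^5$, and this has dimension at most $315$ by Lemma \ref{h5}. Altogether,
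\[\chi_6(\Gamma)\geq9354-315+316=9355.\]

On the other hand, $\set{\Gamma}=g_d^{44}/(\LL-1)^9$, so that
\[\mu\set{\Gamma}^{-1}=t^{-2\dim\Gamma}(1-t^{-2})^{-35}\prod_{i=2}^d(1-t^{-2i})^{-44}.\]
Here the coefficient of $t^{-2\dim\Gamma-6}$ is $\binom{37}3+35\cdot44+44=9354$. By Proposition \ref{mu}, $\mu\set{B\Gamma}\neq\mu\set{\Gamma}^{-1}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secproof}

Take $d=35$ in Section \ref{secgamma}, and let $N:=d^8$. We define $G$ to be the group $G_N$ attached to $\Gamma$ and to the representations $V_1,\dots,V_{35}$. It is defined over $\Z$ and is semisimple. The diagonal tori of its factors commute and generate a split maximal torus.

\begin{proof}[Proof of Theorem \ref{main}]
(a) By Proposition \ref{pgl}, the stack $B\cl\Gamma=(B\PGL_{35})^{44}$ is stably rational. Now apply Theorem \ref{transfer}(a).

(b) Let $k$ be an algebraic closure of $F$, and choose $p\in\set{5,7}$ different from $\on{char}F$. We write $\mu$ also for its composite with base change to $k$. We will show that
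\begin{equation}\label{final}
\mu(\set{BG}\set{G})\neq1.
\end{equation}

The representations $\on{End}(L_s)$ embed $\cl\Gamma$ in $(\GL_{d^2})^{44}$. Together with the $V_j$, they embed $\Gamma$ in $\Delta:=(\GL_{d^2})^{44}\times(\GL_{d^3})^{35}$, a group of dimension less than $37d^6$. By \eqref{quot},
\[\Psi(t):=\mu\set{\Delta}\cdot\big(\mu(\set{B\Gamma}\set{\Gamma})-1\big)=\mu\set{(\Delta/\Gamma)\times\Gamma}-\mu\set{\Delta}.\]
By Propositions \ref{mu} and \ref{gamma}, $\Psi$ is a non-zero polynomial of degree less than $74d^6$.

Suppose that \eqref{final} fails, and let $\ell:=N-1$. By Theorem \ref{transfer}(b),
\[\mu(h)\,\Psi(t)=-(t^{2\ell}-1)\,\mu(y)\,\mu\set{\Delta},\]
where $\mu(y)$ is a polynomial, and $\mu(h)$ does not vanish when $t^2$ is a primitive $\ell$-th root of unity. So $\Psi$ has at least $2\varphi(\ell)$ complex roots, where $\varphi$ is Euler's function. If $\ell$ has $m$ distinct prime factors, then $(m+1)!\leq\ell<16!$, and therefore
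\[\varphi(\ell)\geq\frac{\ell}{m+1}\geq\frac{35^8-1}{15}>37\cdot35^6.\]
This contradicts the bound on the degree of $\Psi$, and proves \eqref{final}.

(c) Suppose that $f(\LL)\set{BG}=g(\LL)$ with $f\neq0$, and embed $G$ in some $\GL_m$. By \eqref{quot}, after multiplying $f$ and $g$ by the same non-zero polynomial we have
\[f(\LL)\set{\GL_m/G}=g(\LL)\set{\GL_m}\]
in the Grothendieck ring of varieties. This equality involves finitely many varieties and scissor relations. We may therefore spread it out over a finitely generated subring of $F$, and specialize it to a finite field.

Count points over all finite extensions $\F_q$ of that field. By Lang's theorem, $|(\GL_m/G)(\F_q)|=|\GL_m(\F_q)|/|G(\F_q)|$. Hence $f(q)=g(q)\,|G(\F_q)|$ for infinitely many $q$. The class $\set{G}$ is a polynomial in $\LL$, and the same polynomial counts the points of $G$. So $f(\LL)=g(\LL)\set{G}$, and thus $f(\LL)(\set{BG}\set{G}-1)=0$. Applying $\mu$, we contradict \eqref{final}.
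\end{proof}

\begin{rmk}
The proof applies to every multiple $N$ of $d^3$ with $\varphi(N-1)>37d^6$, hence to all but finitely many multiples. It also applies with $d=5$ if $\on{char}F\neq5$, and with $d=7$ if $\on{char}F\neq7$. The value $d=35$ serves only to obtain one group for all fields.
\end{rmk}

\end{document}
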